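\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

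\title[Explicit rates of mixing]{Explicit Rates of Mixing for the Teichm\"uller Flow on Quadratic Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the rate of exponential mixing of the Teichm\"uller flow. Over the moduli space of Riemann surfaces of genus $g$ with $n$ punctures, the rate is at least $d^{-C(g+1)}$, where $d=6g-6+2n$ and $C$ is an absolute constant. In every genus it is therefore at least an inverse power of the number of punctures. On any connected component of any stratum, of dimension $d$, the rate is at least $d^{-Cd}$. This makes effective the theorems of Avila--Gou\"ezel--Yoccoz and Avila--Resende.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g,n\ge0$ with $3g-3+n>0$. Write $\cQ_{g,n}$ for the moduli space of integrable quadratic differentials of area one on Riemann surfaces of genus $g$ with $n$ unlabelled punctures. The group $\SL(2,\R)$ acts on it and preserves the Liouville probability measure $\mu$. We denote the rotations by $r_\theta$ and the \emph{Teichm\"uller flow} by $a_t=\operatorname{diag}(e^t,e^{-t})$. An observable $\phi$ is in the \emph{Ratner class} if, for some $0<\alpha\le1$,
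$$
\|\phi\|_\alpha=\|\phi\|_{L^2}+\sup_{\theta\ne0}|\theta|^{-\alpha}\|\phi\circ r_\theta-\phi\|_{L^2}<\infty .
$$
Avila and Resende \cite{AR} proved that the correlations
$$
\operatorname{Cor}_t(\phi,\psi)=\int\phi\,(\psi\circ a_t)\,d\mu-\int\phi\,d\mu\int\psi\,d\mu
$$
of such observables decay exponentially. They give no value for the exponent. We provide one.

\begin{thm}\label{main}
There is an absolute constant $C$ such that on $\cQ_{g,n}$, with $d=6g-6+2n$,
$$
|\operatorname{Cor}_t(\phi,\psi)|\le C\,\|\phi\|_\alpha\|\psi\|_\alpha\,\exp\big(-\alpha\, d^{-C(g+1)}\,t\big)
$$
for all $0<\alpha\le 1$, all $t\ge0$ and all observables $\phi,\psi$.
\end{thm}

Thus, in each genus, the rate of mixing is at least an inverse power of the number of punctures.

\subsection{Strata}
A quadratic differential defines a half-translation surface, whose singular set $\Sigma$ consists of the zeros and the poles. Prescribing their orders, and whether the differential is a square, defines a \emph{stratum}. Let $\cC$ be a connected component of a stratum of surfaces of area one. Its \emph{dimension} $d$ is the complex dimension of the cone over it, that is, $2g-1+\#\Sigma$ for squares and $2g-2+\#\Sigma$ otherwise. The Masur--Veech probability measure on $\cC$, again denoted by $\mu$, is ergodic for $a_t$ \cite{Mas,Ve}. For $(g,n)\neq(1,1)$, the Liouville measure is the Masur--Veech measure of the \emph{principal stratum}, where there are $n$ poles and all zeros are simple.

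\begin{thm}\label{strata}
There is an absolute constant $C$ such that, on every connected component $\cC$ of every stratum, with $d$ its dimension,
$$
|\operatorname{Cor}_t(\phi,\psi)|\le C\,\|\phi\|_\alpha\|\psi\|_\alpha\,\exp\big(-\alpha\, d^{-Cd}\,t\big)
$$
for all $0<\alpha\le 1$, all $t\ge0$ and all observables $\phi,\psi$.
\end{thm}

Exponential mixing was proved in \cite{AGY} for strata of squares and in \cite{AR} for the other strata. Avila and Gou\"ezel \cite{AG} extended it to all algebraic invariant measures, and Hamenst\"adt \cite{Ham} gave another proof of this extension. Magee \cite{Mag} obtained a rate that is uniform over congruence covers of a fixed component. None of these works quantifies the dependence on the stratum.

\subsection{The spectral gap}
Consider the Laplacian along $\SL(2,\R)$ orbits, acting on rotation invariant functions of zero mean in $L^2(\mu)$. Let $\lambda=\lambda(\cC)$ be the minimum of $1/4$ and the bottom of its spectrum. We will prove
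\begin{equation}\label{gaps}
\lambda\ge d^{-Cd}\ \text{ in general},\qquad \lambda\ge d^{-C(g+1)}\ \text{ for principal strata}.
\end{equation}
Both theorems follow from this by representation theory. For flat tori $\lambda=1/4$ is classical, so we assume $\Sigma\ne\emptyset$. We use the main theorem of \cite{AG}: for every $\delta>0$, the spectrum in $(0,1/4-\delta)$ consists of finitely many eigenvalues. In particular $\lambda$ is an eigenvalue whenever $\lambda<1/4$.

\subsection{Outline of the proof}
We partition the unstable leaves into convex polytopes of train track weights, in the spirit of Kerckhoff \cite{Ke}. Within every such polytope, most surfaces have systole at least $d^{-C}$. A discrete version of Forni's variational formula for the Hodge norm \cite{Fo} then shows that the flow is hyperbolic at rate $d^{-C}$, outside exponentially small sets. A Hopf type argument, applied to all pairs of directions, shows that an eigenfunction with tiny eigenvalue is nearly constant along large pieces of stable and unstable leaves. Up to this point all losses are polynomial in $d$. Theorem \ref{strata} follows by covering the thick part with $d^{Cd}$ charts.

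For Theorem \ref{main} we cut the surface along a single vertical segment, in a variant of Veech's zippered rectangles. This identifies the Liouville measure with the uniform measure on one-face trivalent ribbon graphs whose edges carry logarithmic widths. On a tree the shapes at the vertices would be independent. The genus imposes $2g$ constraints, and each costs a polynomial factor. We finish with the isoperimetric inequality for log-concave measures and the rapid mixing of flips on triangulations of a polygon. A bound of the same shape, polynomial in each fixed genus, was obtained by Gross and \v{S}arkovi\'c \cite{GS} for a Markov chain on chord diagrams.

\begin{rem}
One would like to have $\lambda\ge d^{-C}$ for all components. We do not prove this, even for principal strata of large genus, and we do not claim that the exponents in \eqref{gaps} are optimal.
\end{rem}

Throughout, $C$ and $c$ are positive absolute constants which may change from line to line, and $\eps\le c\,d^{-3}$. Since $d\geq 2$, constants can be absorbed into powers of $d$ or of $1/\eps$.

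\section{Period coordinates and Delaunay triangulations}

Let $V$ be the anti-invariant part of the real cohomology of the orientation double cover, relative to the preimage of $\Sigma$. Period coordinates identify a surface locally with a pair $X=(x,y)\in V\oplus V$, and $a_t(x,y)=(e^tx,e^{-t}y)$. The area is bilinear in $(x,y)$. For $w\in V$ we write $X+w=(x+w,y)$, and we let $V^0_X$ be the hyperplane of those $w$ which do not change the area. Functions on $\cC$ are extended to surfaces of all areas by scale invariance.

Take a Delaunay triangulation of $X$ with vertex set $\Sigma$ \cite{MS}. It has at most $3d$ edges. An element $w\in V$ is determined by its values $w(e)$ on the edges, and it defines a linear form $f_1\,dx+f_2\,dy$ on each triangle. Put
$$
\|w\|_X^2=\int_X(f_1^2+f_2^2)=\frac12\sum_e(\cot\alpha_e+\cot\alpha'_e)\,w(e)^2,
$$
where $\alpha_e,\alpha'_e$ are the angles opposite to $e$ (see \cite{BS}). Diagonals of cocircular polygons have weight zero. Hence this norm does not depend on the choice of the Delaunay triangulation, and it is continuous in $X$. For $X\in\cC$ we have $\|x\|_X=1$ and $\Area(X+w)=1+\int f_1$.

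The induced norm on $V\oplus V$ gives a rotation invariant length metric on $\cC$. We let $\Lip(M)$ be the set of functions on $\cC$ that are bounded by $M$ and $M$-Lipschitz.

The flow sends the unstable vector $w$ to $e^sw$, of norm $|w|_s=e^s\|w\|_{a_sX}$. As long as the triangulation does not change, $|w|_s^2=\int f_1^2+e^{4s}\int f_2^2$. Therefore, for almost every $s$,
\begin{equation}\label{forni}
\frac{d}{ds}\log|w|_s=\frac{2\int f_2^2}{\int (f_1^2+f_2^2)}\in[0,2],
\end{equation}
where the right hand side is computed on $a_sX$. The same computation for stable vectors shows that $a_t$ is $e^{2|t|}$-Lipschitz.

Let $\cK_\eps\subset\cC$ be the set of surfaces with no saddle connection shorter than $\eps$.

\begin{lem}\label{thick}
Let $X\in\cK_\eps$.
\begin{enumerate}
\item The Delaunay edges have length at most $C/\eps$, and the areas and angles of the triangles are at least $\eps^C$. The norms $\|w\|_X$ and $\max_e|w(e)|$ agree up to a factor $\eps^{-C}$. A path of length $L\geq 1$ between singularities has the same class as a path made of at most $\eps^{-C}L$ edges.
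\item If $v\in V\oplus V$ and $\|v\|_X\le\eps^{C}$, then $X+v$ is defined and is $1.1$-bi-Lipschitz to $X$. The norms at $X$ and at $X+v$ agree up to a factor $\eps^{-C}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider an immersed flat disc without singularities in its interior. Two of its points with the same image differ by a translation, because a rotation by $\pi$ would force a pole at their midpoint. This translation gives a closed geodesic, so its length is at least $\eps$. If the radius $R$ is large, the concentric unit disc is not embedded. We then get a cylinder of height at least $R$, so $R\le1/\eps$. Thus Delaunay triangles have circumradius at most $C/\eps$ and sides at least $\eps$, which gives (1). For (2), deform each triangle affinely, and apply the last assertion of (1) to the Delaunay edges of each of the two surfaces.
\end{proof}

\section{Recurrence estimates}

Fix $t\in\R$. From each singularity, in each vertical direction, draw a \emph{slit} of length $e^t$. Draw the horizontal separatrices, and the two horizontal rays from the free end of each slit, until they first meet a slit. For almost every $X$, none of these segments stops at an endpoint of a slit, and they cut $X$ into $m\le Cd$ rectangles whose vertical sides lie on slits. The heights satisfy $h_i\le e^t$. Each horizontal segment has one rectangle on one side and one or two on the other. So the widths $\ell_i$ satisfy the switch conditions of a train track.

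Keep the heights and the gluing along the slits. Every positive solution of the switch conditions then defines a surface with the same $y$, and the widths are linear functions of $x$ which determine $x$. The solutions with $\sum\ell_ih_i=1$ form an open convex polytope $\cP_t(X)\subset X+V_X^0$, called the \emph{plaque} of $X$.

Let $\cF_t$ be the $\sigma$-algebra of the partition into plaques. Since $\mu$ is proportional to $\delta(\Area-1)\,dx\,dy$, its conditional measures on plaques are the normalized Lebesgue measures. For $s\ge t$, the gluing data at level $s$ determine those at level $t$, and each width at level $t$ is a sum of widths at level $s$. Hence $\cP_s(X)\subset\cP_t(X)$. Also $a_s\cP_t(X)=\cP_{t-s}(a_sX)$.

Let $\cW_\eps$ be the set of surfaces whose widths at level $0$ are all at least $\eps$.

\begin{lem}\label{rec}
We have $\cW_\eps\subset\cK_\eps$ and $\mu(\cC\setminus\cW_\eps\mid\cF_0)\le Cd^3\eps$. Consequently
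$$
\mu(a_sX\notin\cK_\eps\mid\cF_t)\le Cd^3\eps\qquad\text{for all } s\ge t.
$$
\end{lem}

\begin{proof}
Among the saddle connections $\gamma$ with $|y(\gamma)|\le1$, choose one with $|x(\gamma)|$ minimal, say from $p$ to $q$. By minimality, the right triangle with hypotenuse $\gamma$ and vertical leg at $p$ contains no other singularity. So a horizontal separatrix of $q$ meets a slit within distance $|x(\gamma)|$, and some width is at most $|x(\gamma)|$. This proves the inclusion.

The train track carries a positive measure, so each branch lies on a closed train path that uses each branch at most twice. Adding $m$ such paths gives a solution with entries in $[1,2m]$, hence of area at most $2m^2$. After normalization we get a point of $\cP_0(X)$ with all widths at least $1/(2m^2)$. The homothety centered at this point with ratio $1-2m^2\eps$ maps the plaque into $\cW_\eps$. So $\cW_\eps$ fills a proportion at least $(1-2m^2\eps)^{d-1}$ of the plaque.
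\end{proof}

The \emph{box} of radius $\rho$ at $X$ is $B=\{X+(w,w'):\|w\|_X,\|w'\|_X<\rho\}$. We write $kB$ for the concentric box of radius $k\rho$, and $\overline B\subset\cC$ for the set of surfaces of $B$ rescaled to area one.

\begin{lem}\label{box}
Let $\rho=\eps^A$, where $A$ is a large absolute constant on which $C$ may depend. Every subset of $\cK_\eps$ is covered by at most $\eps^{-Cd}$ boxes of radius $\rho$ centered at its points. The map from such a box $B$ to moduli space is at most $\eps^{-Cd}$-to-one. Moreover $\mu(\overline B)\ge\eps^{Cd}$, and for every $f\ge0$ on $\cC$,
$$
\eps^{Cd}\int_{\overline B}f\,d\mu\le\avg_{2B}f\le\eps^{-Cd}\int_\cC f\,d\mu .
$$
\end{lem}

\begin{proof}
There are at most $d^{Cd}$ combinatorial triangulations, and the edge vectors are bounded by $C/\eps$. This gives the covering.

The preimages of a surface in a box correspond to labelled triangulations of that surface with sides in $[\eps/2,C/\eps]$ and angles at least $\eps^C$. Two distinct edges of such triangulations that leave the same singularity make an angle at least $\eps^C$. Otherwise the endpoint of the shorter one would lie in a triangle adjacent to the longer one. So there are at most $\eps^{-C}$ possible edges, and at most $\eps^{-Cd}$ triangulations.

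In edge coordinates, $V$ is cut out by at most $2d$ equations with bounded integer coefficients and at most three terms. By Hadamard's inequality its integer lattice has covolume between $1$ and $C^d$. Hence the Lebesgue measure of a box lies between $\eps^{Cd}$ and $\eps^{-Cd}$. Since $\mu(\cK_\eps)\ge1/2$, the same is true of the total volume used to normalize $\mu$. The remaining claims follow.
\end{proof}

\section{The contraction estimate}

Put $s_0=4\log(1/\eps)$. Call $X$ \emph{$\eps$-good} if $X$, $a_{s_0}X$ and $a_{-s_0}X$ all belong to $\cK_\eps$. Every Delaunay edge of such a surface satisfies $|x(e)|,|y(e)|\ge\eps^6$, since otherwise it would be shorter than $\eps$ at time $\pm s_0$.

\begin{lem}\label{good}
Let $X$ be $\eps$-good and $w\in V^0_X$.
\begin{enumerate}
\item $\int f_2^2\ge\eps^C\|w\|_X^2$.
\item If $\|w\|_X\le\eps^C$ then $X+w\in\cP_{-s_0}(X)$.
\item If $X+w\in\cP_{s_0}(X)$ then $\|w\|_X\le\eps^{-C}$.
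\end{enumerate}
\end{lem}

\begin{proof}
(1) The values on the two triangles adjacent to an edge $e$ satisfy
$$(f_1-f_1')\,x(e)+(f_2-f_2')\,y(e)=0.$$
So the oscillation of $f_1$ on the surface is at most $\eps^{-C}(\int f_2^2)^{1/2}$. Moreover $\int f_1=0$.

(2) Along the segment from $X$ to $X+w$, the discs of radius $\eps/4$ around the singularities stay embedded and disjoint. The slits have length $\eps^4$, and a horizontal segment inside such a disc meets the slits at most once. Hence all widths stay above $\eps/8$, and the segment cannot leave the plaque.

(3) Let $\ell_i'$ be the widths of $X'=X+w$ at level $s_0$. The function $J$ on $X$ equal to $\ell'_i/\ell_i$ on the $i$-th rectangle is positive and has integral $1$.

Let $e$ be a Delaunay edge. Its empty circumdisc contains a half-disc with diameter $e$. So $e$ is the hypotenuse of an immersed right triangle with a vertical leg at one endpoint $p$ and a horizontal leg at the other endpoint $q$. Thicken the horizontal leg towards the triangle, into a rectangle of height $\eta=\eps^C$. The part outside the triangle lies within $\eps/4$ of $q$. Thus the rectangle has no singularity in its interior, and its vertical sides lie on slits of $p$ and $q$. The integral of $J$ along each of its horizontal segments is $|x'(e)|$. Points of the rectangle with the same image are $\eps$-separated, so it covers each point at most $\eps^{-C}$ times. Therefore $\eta|x'(e)|\le\eps^{-C}$, and Lemma \ref{thick} concludes.
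\end{proof}

\begin{prop}\label{contr}
There is $\beta=d^{-C}$ with the following property. For every $T\ge\beta^{-2}$ there is a set $\cG_T\subset\cC$ of measure at least $1-e^{-\beta T}$ such that the following holds. If $X\in\cG_T$, $w\in V^0_X$, and either $\|w\|_X\le e^{\beta T}$ or $X+w\in\cP_0(X)$, then the straight segment from $X$ to $X+w$ is defined and
$$
\dist\big(a_{-T}X,\,a_{-T}(X+w)\big)\le e^{-\beta T}.
$$
\end{prop}

\begin{proof}
The difference bodies $S_t=\cP_t(X)-\cP_t(X)\subset V_X^0$ decrease with $t$, and $S_t$ depends only on the plaque. If $a_sX$ is $\eps$-good, Lemma \ref{good} gives
\begin{equation}\label{inout}
\{|w|_s\le\eps^C\}\subset S_{s-s_0},\qquad S_{s+s_0}\subset\{|w|_s\le\eps^{-C}\}.
\end{equation}

First take $\eps=cd^{-3}$, and let $k$ be a large power of $d$. Conditionally on $\cF_t$, each time in $[t+s_0,t+k-s_0]$ is good with probability at least $3/4$, by Lemma \ref{rec}. So with conditional probability at least $1/2$, at least half of these times are good. In that case, by \eqref{forni} and Lemma \ref{good}(1), there are good times $s_1<s_2$ in this interval such that $|w|_{s_1}\le\exp(-\eps^Ck)\,|w|_{s_2}$ for all $w\in V_X^0$. By \eqref{inout} and the choice of $k$,
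$$
\mu\big(S_{t+k}\subset\tfrac12S_t\mid\cF_t\big)\ge\tfrac12 .
$$
This event is $\cF_{t+k}$-measurable. By Azuma's inequality, $S_{t+jk}\subset2^{-j/4}S_t$ outside a set of measure $e^{-j/8}$.

Now take $\beta=1/(C'k)$, with $C'$ a large absolute constant, and change $\eps$ to $e^{-2\beta T}$. Then $s_0=8\beta T$. Let $\cG_T$ be the set where $X$ and $a_{-T}X$ are $\eps$-good and $S_{-s_0}\subset2^{-T/(16k)}S_{-T+s_0}$. Its complement has measure at most $Cd^3\eps+e^{-cT/k}\le e^{-\beta T}$. In both cases of the statement $w\in\eps^{-C}S_{-s_0}$, by \eqref{inout}. Hence $|w|_{-T}\le\eps^{-C}2^{-T/(16k)}$. By taking $C'$ large we make this smaller than any prescribed power of $\eps$. It remains to apply Lemma \ref{thick}(2) at $a_{-T}X$.
\end{proof}

\section{Regularity of a slow eigenfunction}

In proving \eqref{gaps} we may assume that $\lambda\le d^{-C_0}$, with $C_0$ a large absolute constant. We do so from now on. Let $F$ be a real, rotation invariant eigenfunction with eigenvalue $\lambda$ and $\|F\|=1$. Norms of functions are taken in $L^2(\mu)$.

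For rotation invariant $\psi$, let $A_t\psi(X)=\avg_\theta\psi(a_{-t}r_\theta X)$. Then $A_tF=\varphi(t)F$, where
$$
\varphi(t)=\avg_\theta\,(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta)^{-\kappa/2},\qquad \kappa=1-\sqrt{1-4\lambda}\in[2\lambda,4\lambda],
$$
is the spherical function. Since $\lambda$ is the bottom of the spectrum, the norm of $A_t$ on functions of zero mean is $\varphi(t)$. We have $\varphi(t)\ge e^{-4\lambda|t|}$, and hence
\begin{equation}\label{slow}
\|F\circ a_t-F\|^2=2-2\varphi(t)\le8\lambda|t|.
\end{equation}

\begin{prop}\label{approx}
There are $M\geq 1/\lambda$ with $\log M=d^C\log(1/\lambda)$ and a rotation invariant $\psi\in\Lip(M)$ such that $\|F-\psi\|\le\lambda$.
\end{prop}

\begin{proof}
Let $\omega(M)$ be the distance from $F$ to the rotation invariant elements of $\Lip(M)$. It tends to $0$ as $M\to\infty$. We will show that
\begin{equation}\label{boot}
\omega(M)\le\omega(M^2)+2M^{-c/d^2}\qquad\text{whenever }\log M\ge1/\beta .
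\end{equation}
Summing over $M,M^2,M^4,\dots$ gives $\omega(M)\le CM^{-c/d^2}$, which implies the proposition.

Choose $\psi_0\in\Lip(M^2)$ rotation invariant with $\|F-\psi_0\|\le\omega(M^2)+1/M$, and subtract its mean. For a fixed smooth bump function $b$ on $[1,2]$, put $\psi=\int b(t)A_t\psi_0\,dt\big/\!\int b\varphi$. This is a convolution by a smooth kernel on $\SL(2,\R)$. So $\psi\in\Lip(CM^2)$, and both $\psi$ and its derivative along the flow have $L^2$ norm at most $C$. Let
$$
T=\frac{20\log M}{\beta},\qquad\psi_\theta=\psi\circ a_{-T}r_\theta,\qquad\Phi=\varphi(T)^{-1}\avg_\theta\psi_\theta .
$$
Then $\|F-\Phi\|\le\omega(M^2)+1/M$. We approximate $\Phi$ by an element of $\Lip(M)$, using parameters $\delta=\eps^{C_1d}$ and $\eps=M^{-1/(C_2d^2)}$, where $1\ll C_1\ll C_2$.

\emph{The thin part.} By Proposition \ref{contr}, the function $\psi\circ a_{-T}$ is within $1/M$, in $L^2$, of its conditional expectation on $\cF_0$. By Lemma \ref{rec} and the rotation invariance of $\cK_\eps$,
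\begin{equation}\label{thin}
\|1_{\cC\setminus\cK_\eps}\Phi\|\le\varphi(T)^{-1}\big(C(d^3\eps)^{1/2}+1/M\big).
\end{equation}

\emph{One direction.} Fix a box $B$ of radius $\eps^A$ centered in $\cK_\eps$. Measure vectors with the norm at its center, and write $D_vf=f(\cdot+v)-f$. Let $E_\theta=r_\theta^{-1}(V\oplus0)$. We claim that
\begin{equation}\label{onedir}
\big(\avg_{4B}|D_v\psi_\theta|^2\big)^{1/2}\le\eps^{-Cd}\sqrt\delta\qquad\text{for }v\in E_\theta,\ \|v\|\le\sqrt\delta .
\end{equation}
To see this, let $Y=(x,y)\in\cC$ and $w\in V$, and put $e^{2s}=\Area(Y+w)$. Then
\begin{equation}\label{areafix}
Y+w=e^s\,a_s(Y+w_0),\qquad w_0=e^{-2s}(x+w)-x\in V^0_Y .
\end{equation}
Apply this with $Y$ the normalization of $r_\theta X$, for $X\in 4B$. Here $|s|\le\sigma=\eps^{-C}\sqrt\delta$ and $\|w_0\|_Y\le1$. If $Y\in\cG_T$, then $\psi_\theta(X+v)$ is within $1/M$ of $\psi(a_{s-T}Y)$. The function
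$$\sup_{|s|\le\sigma}|\psi(a_{s-T}Y)-\psi(a_{-T}Y)|$$
has $L^2$ norm at most $C\sigma$, by the bound on the flow derivative. The complement of $\cG_T$ contributes at most $1/M$. So \eqref{onedir} follows from Lemma \ref{box}.

\emph{Two directions.} Let $\chi$ be a cutoff equal to $1$ on $2B$ and supported in $3B$, with gradient at most $\eps^{-C}$. Let $\|v\|\le2\delta$. If $|\sin(\theta-\theta')|\ge C\sqrt\delta$, write $v=v_1+v_2$ with $v_1\in E_\theta$ and $v_2\in E_{\theta'}$, both of norm at most $\sqrt\delta$. By \eqref{onedir}, up to an error $\eps^{-Cd}\sqrt\delta$, the average over $4B$ of $\chi\, D_v\psi_\theta\,D_v\psi_{\theta'}$ equals
$$
\avg_{4B}\big(\chi\,D_{v_2}\psi_\theta\cdot D_{v_1}\psi_{\theta'}\big)=\avg_{4B}\big(D_{-v_1}(\chi\,D_{v_2}\psi_\theta)\cdot\psi_{\theta'}\big).
$$
The difference $D_{-v_1}$ falls either on $\chi$ or on $\psi_\theta$. So, by \eqref{onedir} again, this is at most $\eps^{-Cd}\sqrt\delta$ in absolute value. The other pairs $(\theta,\theta')$ have measure at most $C\sqrt\delta$, and each contributes at most $\eps^{-Cd}$. Hence
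\begin{equation}\label{twodir}
\avg_{2B}|D_v\Phi|^2\le\varphi(T)^{-2}\eps^{-Cd}\sqrt\delta\qquad\text{for }\|v\|\le2\delta .
\end{equation}

\emph{Smoothing.} Cover $\cK_\eps$ by half-boxes $\frac12B_j$ as in Lemma \ref{box}. Let $\chi_j$ be a cutoff equal to $1$ on $\frac12B_j$ and supported in $B_j$. On $B_j$, let $\Phi_j(X)$ be the average of $\Phi(X+\Area(X)^{1/2}v)$ against a standard bump function on $\{\|v\|\le\delta\}$. On $\cC$ put
$$\Phi'=\frac{\sum\chi_j\Phi_j}{\max(1,\sum\chi_j)},$$
the sums being over $j$ and over the preimages in $B_j$. Then $\Phi'\in\Lip((\eps\delta)^{-Cd})\subset\Lip(M)$. By \eqref{thin} and \eqref{twodir},
$$
\|\Phi-\Phi'\|\le\varphi(T)^{-1}\big(C(d^3\eps)^{1/2}+\eps^{-Cd}\delta^{1/4}\big)\le\eps^{1/4}.
$$
In the last step we used $\varphi(T)^{-1}\le M^{80\lambda/\beta}\le\eps^{-1/8}$, which holds since $\lambda\le d^{-C_0}$. Averaging $\Phi'$ over rotations gives \eqref{boot}.
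\end{proof}

Fix $M$ and $\psi$ as in Proposition \ref{approx}, and put $N_0=4\log M=d^C\log(1/\lambda)$. Since $|F|\le|F-\psi|+M$,
\begin{equation}\label{small}
\int_E(|F|+M)^2\le10\lambda^2\qquad\text{for every event $E$ of probability at most }e^{-N_0}.
\end{equation}

\begin{prop}\label{leaf}
We have $\|F-{\mathbb E}(F\mid\cF_0)\|^2\le N_0^C\lambda$. Moreover, for every $N\ge N_0$ there are functions $\Psi^u,\Psi^s$ bounded by $M$ and a function $R\ge0$, with $\|R\|^2\le N^C\lambda$, such that the following holds for almost every $X\in\cC$. Let $Y=X+(w,0)$ be the endpoint of a straight segment in the cone over $\cC$, with $\|w\|_X\le e^N$ and $|\log\Area(Y)|\le N$. Then
$$|F(X)-\Psi^u(Y)|\le R(X).$$
The same holds for $Y=X+(0,w)$, with $\Psi^s$ in place of $\Psi^u$.
\end{prop}

\begin{proof}
Let $T=CN/\beta$. By \eqref{slow}, $\|F-\psi\circ a_{t-T}\|^2\le N^C\lambda$ for $|t|\le N+1$. By Proposition \ref{contr}, $\psi\circ a_{-T}$ is within $\lambda$ of an $\cF_0$-measurable function. Taking $N=N_0$ gives the first claim.

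Put $\Psi^u=\int_0^1\psi\circ a_{t-T}\,dt$, and write $Y=e^sa_s(X+w_0)$ as in \eqref{areafix}. Then $|s|\le N/2$ and $\|w_0\|_X\le e^{3N}$. If $X\in\cG_T$, then $\Psi^u(Y)$ is within $Me^{N+2}e^{-\beta T}\le\lambda$ of $\int_0^1\psi(a_{t+s-T}X)\,dt$. So we may take
$$
R=\lambda+\int_{-N}^{N+1}|\psi\circ a_{t-T}-F|\,dt+(|F|+M)1_{\cC\setminus\cG_T},
$$
and the bound on $\|R\|$ follows from \eqref{small}. For the stable case, rotate by $\pi/2$ and add the two functions $R$.
\end{proof}

\section{The spectral gap of an arbitrary component}

\begin{prop}\label{gapall}
For every component, $\lambda\ge d^{-Cd}$.
\end{prop}

\begin{proof}
Take $\eps=cd^{-3}$ so small that $\mu(\cC\setminus\cW_\eps\mid\cF_0)\le1/100$. Let $O$ be the open set of surfaces whose saddle connections are all longer than $\eps/3$. We first show that almost all of $\cW_\eps$ lies in one connected component $W$ of $O$.

The set $\cP_0(X)\cap\cW_{\eps/e}$ is convex, non-empty and contained in $O$. Let $W(X)$ be the component containing it. For $0\le t\le1$, pick $Y\in\cP_0(a_tX)\cap\cW_\eps$. Then $a_{-t}Y\in\cP_0(X)\cap\cW_{\eps/e}$, and the orbit segment from $a_{-t}Y$ to $Y$ stays in $O$. So $W(a_tX)=W(X)$, and $W(X)$ is almost everywhere constant by ergodicity.

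Cover $W$ by at most $d^{Cd}$ boxes $B_j$ centered in $W$. Choose the radii, two inverse powers of $d$, so that larger concentric boxes $B'_j$ satisfy $\overline B_i\subset\overline{B'_j}$ whenever $\overline B_i$ meets $\overline B_j$. Apply Proposition \ref{leaf} with $N=N_0$. For almost all $(x,y)$ and $(x',y')$ in $2B_j'$,
$$
|F(x,y)-F(x',y')|\le R(x,y)+2R(x',y)+R(x',y').
$$
By Lemma \ref{box} there are constants $m_j$ with $\int_{\overline{B_j'}}(F-m_j)^2\le d^{Cd}\|R\|^2$. Hence $|m_i-m_j|^2\le d^{Cd}\|R\|^2$ whenever $\overline B_i$ meets $\overline B_j$. Since $W$ is connected, a single constant $m$ satisfies
$$\int_{\cW_\eps}(F-m)^2\le d^{Cd}N_0^C\lambda.$$

The first claim of Proposition \ref{leaf} gives $\int_{\cC\setminus\cW_\eps}F^2\le1/50+N_0^C\lambda$. As $F$ has zero mean,
$$
1+m^2=\int(F-m)^2\le d^{Cd}N_0^C\lambda+\frac1{25}+\frac{m^2}{50}.
$$
So $d^{Cd}\log^C(1/\lambda)\,\lambda\ge1/2$, and the result follows.
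\end{proof}

\section{The ribbon graph model}\label{model}

From now on $\cC$ is the principal stratum and $d=6g-6+2n$. If $n\le3$ then $d\le6g$, and Proposition \ref{gapall} already gives \eqref{gaps}. So we assume $n\ge4$.

Let $\cX$ be the space of surfaces of the stratum, of any area, with an ordered pair $(p,q)$ of distinct poles. Give it the probability measure $\nu$ proportional to $e^{-\Area}$ times Lebesgue measure. Its projection to $\cC$ is $\mu$.

\subsection{Coordinates}
Let $\Omega$ be the set of connected ribbon graphs of genus $g$ with one face and $n-1$ leaves, one of which is the \emph{root}, and whose other vertices are trivalent. Such a graph has $4g-3+n$ trivalent vertices, and $d$ edges besides the root edge. It has no loops and no faces of length two. For $G\in\Omega$, let $\cA_G\subset\R^d$ be the set of \emph{labels} $u=(u_e)$, with $u=0$ on the root edge, such that the widths $x_e=e^{u_e}$ satisfy the strict triangle inequalities at every trivalent vertex.

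Given $u\in\cA_G$ and $y\in\R^d_+$, take a rectangle of width $x_e$ and height $y_e$ for each non-root edge. Its horizontal sides correspond to the ends of $e$. Glue these sides as follows, respecting the ribbon structure.
\begin{itemize}
\item At a leaf, fold the side in half. This creates a pole.
\item At a trivalent vertex not adjacent to the root, glue the three sides along a tripod. This creates a simple zero.
\item At the vertex adjacent to the root, with widths $x_1,x_2$, align the two sides at their ends away from the root. Glue them along the length $\min(x_1,x_2)$ and fold the excess in half. This creates the pole $q$.
\end{itemize}
The vertical sides form a single boundary circle. It is straight except at the point $z$ where the excess was folded. Zip this circle starting from $z$; the opposite point becomes the pole $p$. If $x_1=x_2$, then $q=z$. We denote the resulting surface by $(G,u,y)$.

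\begin{lem}\label{coord}
Up to null sets, this is a bijection from $\bigsqcup_G\cA_G\times\R_+^d$ to $\cX$. For each $G$, the $x_e$ and the $y_e$ are linear coordinates for the real and imaginary parts of the periods. Under $\nu$, the pair $(G,u)$ is uniformly distributed in $\bigsqcup_G\cA_G$. Given $(G,u)$, the products $x_ey_e$ are independent exponential variables of mean one.
\end{lem}

\begin{proof}
The horizontal ray from $q$ meets the zipped boundary first at $z$, at distance $|x_1-x_2|/2$, and next at distance $(x_1+x_2)/2$. The triangle inequalities at the root say that $1/2$ lies between these distances. So the zipped boundary is the vertical ray from $p$, stopped when it first meets the horizontal segment of length $1/2$ from $q$.

Conversely, this stopped ray exists on almost every surface. Cut along it. Then cut along the horizontal separatrices of the singularities other than $p$, and along the horizontal line through $z$, until they meet it. This recovers the rectangles.

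Periods can be computed along horizontal and vertical paths in the cut surface, so they are linear in $x$ and $y$. This remains true across $x_1=x_2$, where the signed distance $(x_1-x_2)/2$ from $q$ to $z$ changes sign. The area is $\sum x_ey_e$. On the principal stratum the area is a non-degenerate flat pairing between real and imaginary parts, and Lebesgue measure is a constant multiple of the volume defined by this pairing. Hence $\nu$ is proportional to $e^{-\sum x_ey_e}dx\,dy=du\prod x_ee^{-x_ey_e}dy_e$, with a constant independent of $G$.
\end{proof}

Let $e$ be an edge with trivalent endpoints. Let $e_1,e_2$ be the other edges at one end and $e_3,e_4$ those at the other end, numbered in one of the two cyclic orders around $e$. If the root edge is among them, we call it $e_2$. The \emph{flip} at $e$ replaces $e$ by an edge $e'$ separating $e_2,e_3$ from $e_4,e_1$. It gives a graph $G'\in\Omega$.

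\begin{lem}\label{flip}
Suppose that $x_{e_1}+x_{e_3}>x_{e_2}+x_{e_4}$. Put $x_{e'}=x_{e_1}+x_{e_3}-x_e$, and keep the other coordinates. Then the gluing for $G$ with $y_e=0$ and the gluing for $G'$ with $y_{e'}=0$ give the same surface of the stratum.
\end{lem}

\begin{proof}
Suppose first that $e_2$ is not the root edge. When $y_e=0$, the zeros at the ends of $e$ are joined by a horizontal segment of length $(x_{e_1}+x_{e_3}-x_{e_2}-x_{e_4})/2>0$. The two tripods merge into an H-shaped tree. The rectangle of $e$ has collapsed onto one of the two diagonal paths of this tree. The other diagonal path has length $x_{e_1}+x_{e_3}-x_e$, and we may regard it as the collapsed rectangle of $e'$.

If $e_2$ is the root edge, the inequality says that the zero at the other end of $e$ lands on the horizontal ray from $q$, at distance more than $1/2$. The ray may be continued around this zero on either side. One choice gives $G$. The other gives $G'$, with $x_{e_3}-x_{e'}=x_e-x_{e_1}$, since $z$ is unchanged.
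\end{proof}

\subsection{Shapes and volumes}
At a trivalent vertex $v$ with edges numbered $1,2,3$, put
$$
\xi_v=u_1-u_2,\qquad h_v=\log(x_1+x_2)-u_3,\qquad\theta_v=\log\coth(h_v/2).
$$
The triangle inequalities are equivalent to $h_v>0$ and $|\xi_v|<\theta_v$. This region of \emph{shapes} has area $\pi^2/2$, which is the factor attached to a simple zero in the genus zero volume formula of \cite{AEZ}. For a uniform shape, $\xi_v$ has the even unimodal density $\varrho(\xi)=2\pi^{-2}\log\coth(|\xi|/2)$. The \emph{spread} at $v$ is $\max|u_i-u_j|$. The shapes of spread larger than $m$ have area at most $Ce^{-m}$.

Let $\Lambda$ be a set of at most five edges. Let $\Gamma$ be the smallest connected subgraph of $G$ containing the root edge, $\Lambda$, and all cycles. A \emph{node} is a vertex with three edges in $\Gamma$. The \emph{marked} edges are the root edge, the edges of $\Lambda$, and the edges at nodes. There are at most $C(g+1)$ of them. They are joined by at most $C(g+1)$ \emph{chains} of vertices with exactly two edges in $\Gamma$. At a vertex of a chain we number these two edges $1$ and $2$. At the remaining trivalent vertices other than nodes, edge $3$ is the one leading to $\Gamma$.

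Let $\zeta$ consist of the labels of the non-root edges of $\Gamma$, together with the $\xi_v$ at vertices with fewer than two edges in $\Gamma$. Let $h=(h_v)$, where $v$ ranges over trivalent vertices other than nodes. The labels are recovered from $(\zeta,h)$ by moving away from $\Gamma$. This map has Jacobian $1$ and is $Cd$-Lipschitz for the sup norms. Every $\xi_v$ is linear in $\zeta$. Let $U$ be the vector of labels of the non-root marked edges. The inequalities at the nodes involve only $U$, and they hold automatically if $|U|_\infty\le1/4$.

Let $N\ge d^C$. Taking $\Lambda=\emptyset$, define $\cA^*_G\subset\cA_G$ by requiring spread at most $N$ at the nodes, and $e^{-N}\le\theta_v\le N$ at the other trivalent vertices. On this set $|u|_\infty\le CdN$. Put $Z_0=(\pi^2/2)^{4g-3+n}$. Below, $D$ stands for $N^{C(g+1)}$, with a constant $C$ that may change.

\begin{lem}\label{volume}
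For every $G\in\Omega$:
\begin{enumerate}
\item $\vol\cA_G\le DZ_0$ and $\vol(\cA_G\setminus\cA_G^*)\le e^{-cN}Z_0$.
\item Let $\Lambda$ be a set of at most five non-root edges, and let $I_f\subset[-1/4,1/4]$, for $f\in\Lambda$, be intervals of length $1/100$. The set of $u\in\cA_G$ with $u_f\in I_f$ for all $f\in\Lambda$ has volume at least $Z_0/D$. In particular $\vol\cA_G\ge Z_0/D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a trivalent vertex $v$, a set $E$ of shapes and $m\ge1$. We claim that the labellings with all spreads at most $m$ and with shape in $E$ at $v$ have volume at most $\operatorname{area}(E)(Cm)^{2g}Z_0$. Since the conditions are invariant under adding a constant to all labels, we may fix a label at $v$ instead of the root label. Explore the graph from $v$, one vertex at a time. A new vertex with one, two or three known labels contributes a factor at most $\pi^2/2$, $2m$ or $1$ respectively. At most $2g$ vertices have more than one known label. This proves the claim.

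Summing over dyadic values of the maximal spread gives the first bound. It also gives the bound $e^{-cN}Z_0$ for the labellings with some spread above $N/2$. The other points of $\cA_G\setminus\cA^*_G$ have $\theta_v>N$ at some vertex, and such shapes have area at most $CNe^{-N}$.

(2) Restrict to $|U|_\infty\le1/4$ and integrate out all variables except $U$. Each trivalent vertex other than a node gives a factor $\pi^2/2$. A chain with $k$ vertices gives in addition the convolution $\varrho^{*k}$, evaluated at the difference of its end labels. By unimodality and Chebyshev's inequality, a sum of $k-1$ independent variables with density $\varrho$ lies in $[-1,1]$ with probability at least $c/k$. Since $\varrho\ge c$ on $[-2,2]$, we get $\varrho^{*k}\ge c/d$ on $[-1,1]$. There are at most $C(g+1)$ nodes, chains and marked edges.
\end{proof}

\section{Poincar\'e inequalities for the model}

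We use the isoperimetric inequality of Lov\'asz and Simonovits \cite{LS}. Let $P$ be a log-concave probability measure on a convex set of Euclidean diameter at most $\Delta$. If this set is partitioned into measurable sets $S_1,S_2,S_3$ with $\dist(S_1,S_2)\ge\eta$, then
$$P(S_3)\ge\frac{2\eta}{\Delta}\min\big(P(S_1),P(S_2)\big).$$

\begin{lem}\label{logc}
For such a measure, let $f$ be bounded and suppose that $|f(\zeta)-f(\zeta')|\le r(\zeta)+r(\zeta')$ whenever $|\zeta-\zeta'|\le\eta$. Then $\Var_Pf\le C(1+\Delta/\eta)^2\int r^2\,dP$.
\end{lem}

\begin{proof}
Let $m$ be a median of $f$, let $t>m$, and put $K=1+\Delta/\eta$. The sets $\{f-r>t\}$ and $\{f+r<t\}$ are $\eta$-separated. Hence $P(f>t)\le KP(|f-t|\le r)$. Multiply by $2(t-m)$ and integrate in $t$, then do the same for $t<m$. This gives $\int(f-m)^2\le8K\int r(|f-m|+r)$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

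\begin{lem}\label{fixed}
Let $f$ be bounded on $\cA_G^*$, with $|f(u)-f(u')|\le r(u)+r(u')$ whenever $|u-u'|_\infty\le1/d$. Then there is a constant $m_G$, with $|m_G|\le\sup|f|$, such that
$$\int_{\cA^*_G}(f-m_G)^2\le D\int_{\cA_G^*}r^2.$$
\end{lem}

\begin{proof}
We take $\Lambda=\emptyset$ and replace $h_v$ by $\sigma_v=\log\theta_v\in[-N,\log N]$. Note that $|dh_v/d\sigma_v|=\theta_v/\sinh\theta_v\le1$. For fixed $\sigma$, the conditions $|\xi_v|<\theta_v$ define a centrally symmetric convex set $K_\sigma$ of values of $\zeta$. Put $K^0_\sigma=K_\sigma\cap\{|U|_\infty\le1/4\}$, and let $\cA^0\subset\cA_G^*$ be the union of these sets. Lemma \ref{logc} will be applied with $\Delta\le N^C$ and $\eta=d^{-C}$.

\emph{Reduction to $\cA^0$.} Let $k\le C(g+1)$ be the dimension of $U$. If $k=0$ then $\cA^0=\cA^*_G$. Otherwise, the conditions at the nodes define a set of values of $U$ which is star-shaped about $0$, because $x\mapsto x^s$ preserves the triangle inequalities for $0\le s\le1$. Write $U=sU_0$ with $|U_0|_\infty=1$.

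For fixed $(\sigma,U_0)$, the remaining variables range over a convex set, with the log-concave density $s^{k-1}$. The volume of the slice $K_\sigma\cap\{U=sU_0\}$ does not increase with $s\geq 0$, by symmetry and the Brunn--Minkowski inequality. So the part $s\le1/4$ carries a proportion at least $(CdN)^{-k}$ of the mass. Applying Lemma \ref{logc} to these convex sets and integrating, we get for every constant $m$
$$
\int_{\cA_G^*}(f-m)^2\le D\int_{\cA^*_G}r^2+D\int_{\cA^0}(f-m)^2 .
$$

\emph{The set $\cA^0$.} Let $\bar f(\sigma)$ and $\bar r(\sigma)^2$ be the averages of $f$ and $r^2$ on $K^0_\sigma$. By Lemma \ref{logc}, the variance of $f$ on $K_\sigma^0$ is at most $N^C\bar r(\sigma)^2$. If $|\sigma-\sigma'|\le d^{-C}$, then $e^{-1/d}K_\sigma^0$ is contained in both $K^0_\sigma$ and $K^0_{\sigma'}$, and fills a proportion at least $c$ of each. The labellings given by $(\zeta,\sigma)$ and $(\zeta,\sigma')$ differ by at most $1/d$. Hence
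$$|\bar f(\sigma)-\bar f(\sigma')|\le N^C\big(\bar r(\sigma)+\bar r(\sigma')\big).$$

The marginal density of $\sigma$ on $\cA^0$ is
$$
Q(\sigma)\prod_v\frac{2\theta_v^2}{\sinh\theta_v},\qquad Q(\sigma)=\frac{\vol K^0_\sigma}{\prod_v2\theta_v}.
$$
The product is log-concave in $\sigma$, since $\sinh(e^{\sigma})$ is a positive combination of exponentials. We claim that $1/D\le Q\le1$. Each marked edge meets at most one chain. So $Q$ is a product of factors $1/2$ and of one factor for each chain. Let $\Xi$ be the sum, along the chain, of independent variables uniform in $[-\theta_v,\theta_v]$. The factor of the chain lies between $c\,{\mathbb P}(|\Xi|\le1/8)$ and $1$. As $\Xi$ is symmetric, unimodal and bounded by $dN$, this probability is at least $c/(dN)$. This proves the claim.

Now apply Lemma \ref{logc} to $\bar f$ and to the product density, and let $m_G$ be the mean of $\bar f$. Restoring $Q$ costs a factor $D$. Thus $\int_{\cA^0}(f-m_G)^2\le D\int_{\cA^0}r^2$.
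\end{proof}

\begin{lem}\label{graphs}
For every function $G\mapsto m_G$ on $\Omega$, with mean $m$,
$$
\sum_G(m_G-m)^2\le D\sum_{G\sim G'}(m_G-m_{G'})^2,
$$
where the last sum is over flips.
\end{lem}

\begin{proof}
We use two known facts. First, the flip walk on triangulations of a convex $k$-gon has spectral gap at least $k^{-C}$ \cite{MT}. Second, $\Omega$ is connected under flips. Indeed, its elements are dual to the triangulations of a genus $g$ surface with $n-1$ vertices on its only boundary component, and any two of these are related by flips \cite{Hat}.

Each $G$ has between $1$ and $(d+1)^{2g}$ spanning trees. Cutting the $2g$ edges outside a spanning tree gives a rooted plane trivalent tree with $k=n-1+4g$ leaves, that is, a triangulation of a $k$-gon. It also gives a \emph{pattern}, which records the sides to be glued in pairs. There are at most $k^{4g}$ patterns, and each can be combined with every triangulation. Flips of the triangulation are flips of $G$. So the variance within each pattern is controlled by the first fact.

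Call two patterns adjacent if they come from spanning trees of the same graph that differ by the exchange of one edge. This exchange glues one pair of sides and cuts along one diagonal, and it can be performed on every triangulation containing that diagonal. By the asymptotics of the Catalan numbers, these form a proportion at least $ck^{-3/2}$ of all triangulations. So the squared difference between the means of two adjacent patterns is at most $k^C$ times the sum of their variances.

Any two spanning trees of a graph are related by exchanges, and every edge belongs to some spanning tree. By the second fact, the graph of patterns is therefore connected. Chaining along paths in this graph gives the result.
\end{proof}

\section{From the model to the Teichm\"uller flow}

\begin{prop}\label{gapprinc}
For principal strata, $\lambda\ge d^{-C(g+1)}$.
\end{prop}

\begin{proof}
We use Section \ref{model} with $N=CN_0$. Let $E\subset\cX$ be the event that some $x_ey_e$ is outside $[e^{-N},e^N]$, or that the normalized surface is outside $\cK_{e^{-N}}$. By Lemmas \ref{rec} and \ref{coord}, $\nu(E)\le e^{-N_0}$.

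Let $X=(G,u,y)\notin E$ with $u\in\cA_G^*$, and put $L=e^{CdN}$. We claim that a change of the $x_e$, or of the $y_e$, by at most $L$ is a vector $w$ with $\|w\|_X\le L^{Cd}$. The coordinate $y_e$ is the imaginary period of a path joining two singularities across the rectangle of $e$. The coordinate $x_e$ is the real period of a loop at $p$ which follows the zipped boundary, crosses this rectangle horizontally, and returns. These paths have length at most $L$. By Lemma \ref{thick}(1), the values of $w$ on the Delaunay edges are the unique solution of a linear system with at most $3d$ unknowns and integer coefficients bounded by $L^C$. The claim follows from Cramer's rule.

Apply Proposition \ref{leaf} with $Cd^2N$ in place of $N$, and add $(|F|+M)1_E$ to $R$. By \eqref{small} we still have $\int R^2d\nu\le N^C\lambda$. Let $y^*_e=1/x_e$, and define on $\cA^*_G$
$$
f(G,u)=\Psi^s(G,u,y^*),\qquad r(G,u)^2={\mathbb E}(R^2\mid G,u).
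$$
For fixed $G$, the coordinates $(x,y)$ range over a convex set. So Proposition \ref{leaf} gives $|F-f|\le R$ whenever $u\in\cA_G^*$. It also gives the next two inequalities, outside a null set on which we put $r=\infty$.

First, let $u,u'\in\cA^*_G$ with $|u-u'|_\infty\le1/d$. Comparing with $\Psi^u(G,u',y)$, we get
$$|f(G,u)-f(G,u')|\le2R(G,u,y)+2R(G,u',y)$$
for almost every $y$. The minimum of the conditional densities of $y$ given $u$ and given $u'$ has total mass at least $1/e$. Integrating against it,
\begin{equation}\label{lip}
|f(G,u)-f(G,u')|\le C\big(r(G,u)+r(G,u')\big).
\end{equation}

Second, let $(G,u)$ and $(G',u')$ be related as in Lemma \ref{flip}, with $u\in\cA_G^*$ and $u'\in\cA^*_{G'}$. Compare both with the value of $\Psi^s$ at the common surface, where $y_e=0$ and the other heights are those of $y^*$. This gives
\begin{equation}\label{jump}
|f(G,u)-f(G',u')|\le2r(G,u)+2r(G',u').
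\end{equation}

Put $I_G=\int_{\cA^*_G}r^2$. By \eqref{lip} and Lemma \ref{fixed} there are constants $m_G$, with $|m_G|\le M$, such that $\int_{\cA_G^*}(f-m_G)^2\le DI_G$.

For a flip at $e$, consider the labellings with $u_{e_1},u_{e_3}\in[0.04,0.05]$ and $u_{e_2},u_{e_4},u_e\in[0,0.01]$. Lemma \ref{flip} applies to them, and the Jacobian of $u\mapsto u'$ is bounded above and below. By Lemma \ref{volume}, those with $u\in\cA_G^*$ and $u'\in\cA_{G'}^*$ have volume at least $Z_0/D$. Integrating \eqref{jump} over them gives
$$Z_0(m_G-m_{G'})^2\le D(I_G+I_{G'}).$$
By Lemmas \ref{graphs} and \ref{volume}(1), there is $m$ with $|m|\le M$ such that
$$
\sum_G\int_{\cA_G^*}(f-m)^2\le D\sum_GI_G .
$$
Divide by $\sum_G\vol\cA_G$. The event $u\notin\cA_G^*$ has probability at most $De^{-cN}\le e^{-N_0}$, so \eqref{small} applies to it. We obtain
$$
1\le\int(F-m)^2d\nu\le D\lambda .
$$
Since $D=(d^C\log(1/\lambda))^{C(g+1)}$, this says that
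$$\log(1/\lambda)\le C(g+1)\big(\log d+\log\log(1/\lambda)\big).$$
As $g\le d$, it follows that $\log(1/\lambda)\le C(g+1)\log d$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{strata}]
Let $\kappa=1-\sqrt{1-4\lambda}\ge2\lambda$ and $k=\lceil1/\kappa\rceil\le1/\lambda$. By the definition of $\lambda$, the representation of $\SL(2,\R)$ on functions of zero mean has a dense set of vectors whose matrix coefficients lie in $L^p$ for all $p>2k$. By \cite{CHH}, its matrix coefficients between unit $\SO(2,\R)$-finite vectors are bounded by the $k$-th root of the Harish-Chandra function, times the square root of the product of the dimensions that the vectors generate under rotations. The Harish-Chandra function at $a_t$ is at most $Ce^{-t/2}$. So if $\phi$ and $\psi$ contain only rotation frequencies of size at most $Q\geq 1$, then
$$
|\operatorname{Cor}_t(\phi,\psi)|\le CQe^{-\lambda t/2}\|\phi\|\,\|\psi\|.
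$$
Removing the frequencies above $Q$ from an arbitrary $\phi$ changes it by at most $CQ^{-\alpha}\|\phi\|_\alpha$ in $L^2$. Taking $Q=e^{\lambda t/4}$ we get
$$
|\operatorname{Cor}_t(\phi,\psi)|\le C\|\phi\|_\alpha\|\psi\|_\alpha\,e^{-\alpha\lambda t/4}.
$$
The theorems now follow from Propositions \ref{gapprinc} and \ref{gapall}.
\end{proof}

\end{document}
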